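\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ob}{\bar\omega}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\tv}[1]{\|#1\|_{\rm TV}}

\title{Long-term statistics of the hyperviscous 2D stochastic Navier--Stokes equations at large Reynolds number:\\ mixing, numerical accuracy and the enstrophy cascade}
\author{Claude}
\date{Autonomous unpublished manuscript}

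\begin{document}
\maketitle

\begin{abstract}
We study the 2D stochastic Navier--Stokes equations with hyperviscosity of order $s\ge 8$ on a non-square rectangular torus. The noise is independent of the viscosity $\nu$ and acts mainly at the scale of the box. When it is nondegenerate, we prove exponential mixing in total variation on the optimal time scale $1/\nu$, with constants independent of $\nu$. We deduce that the uniform in time weak error of a semi-implicit Euler spectral Galerkin scheme is bounded by $\nu^{-6}$ times a fixed power of the mesh. Stationary statistics can therefore be computed at a cost polynomial in the Reynolds number. We also establish a direct enstrophy cascade: a fixed fraction of the injected enstrophy crosses every large wavenumber up to a negative power of $\nu$. This last result allows noise on only four Fourier modes. All three theorems follow from a new mechanism, by which the enstrophy balance forces the flow to become laminar with a probability that does not vanish with $\nu$.
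\end{abstract}

\tableofcontents

\section{Introduction}

Much of what is known quantitatively about turbulent statistics comes from long simulations. For the randomly forced 2D Navier--Stokes equations this practice has a rigorous basis. The equations mix exponentially \cite{HM06,HM08,KS}, and Glatt-Holtz and Mondaini \cite{GHM} proved that a fully discrete scheme inherits the mixing and is weakly accurate for all time.

These are results at fixed viscosity $\nu$. The coupling probabilities that their proofs provide are exponentially small in a power of $1/\nu$, or smaller, and in \cite{GHM} even the orders of convergence depend on $\nu$. They leave open whether the statistical steady state at large Reynolds number can be reached in any realistic time, by the fluid or by a computer. The difficulty is that one viscous time contains an unbounded number of turnover times, and very little is known about the Euler dynamics over such periods.

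This paper answers the question for hyperviscous dissipation, which is widely used in simulations of 2D turbulence \cite{BE}. The hyperviscous term may be an arbitrarily small fixed multiple of $\nu(-\Delta)^8$ added to the usual viscosity. We cannot remove it, and we do not treat the square torus. Section \ref{sec:outlook} explains both restrictions.

\subsection{A Laminar Route to Uniform Contraction}

We first describe the argument informally. In viscous units the nonlinearity is multiplied by a large number $R$. The basic estimates that do not see $R$ are the balances of energy and enstrophy. They show that, with probability independent of $R$, the flow reaches a state dominated by the lowest Fourier mode, which is a shear flow. The remainder is small, but it does not tend to zero as $R\to\infty$. It is thus far too large for the stability theory of shear flows.

The main step closes this gap. Suppose the non-shear part of the vorticity has size $b$, where $b$ lies between a negative power of $R$ and a small constant. The shear carries this part to high frequencies before the nonlinearity can interfere, and the dissipation rate becomes as large as a negative power of $b$. But the mean dissipation rate is fixed by the noise. Such times are therefore rare, and at most times the flow is a shear flow up to a negative power of $R$.

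This laminar state persists for a viscous time. During that time two solutions can be coupled at a cost independent of $R$. Also, the enstrophy injected into the non-shear modes is then dissipated at very small scales, which gives the cascade.

\subsection{Results for the Stochastic Navier--Stokes Equations and Their Approximation}

Let $\mathbb T^2_\kappa=(\mathbb R/2\pi\kappa^{-1}\ZZ)\times(\mathbb R/2\pi\ZZ)$, with wave vectors $\ell=(k,n)\in(\kappa\ZZ\times\ZZ)\setminus\{0\}$. Let $H$ be the space of real mean-free $L^2$ functions, with norm $\|\cdot\|$ for the normalized measure. We consider the vorticity equation
\begin{equation}\label{eq:snse}
d\xi+(\nu A\xi+\mathbf u\cdot\nabla\xi)\,dt=\sigma\,dW,\qquad \mathbf u=\mathcal K*\xi .
\end{equation}
Here $\mathcal K$ is the Biot--Savart kernel, $W$ is a cylindrical Wiener process on $H$, and $A,\sigma$ are Fourier multipliers with even symbols, independent of $\nu$. We use the following hypotheses.
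\begin{itemize}
\item[(H1)] $\kappa>1$, $A_\ell\ge A_{(0,1)}=1$, and $c|\ell|^{2s}\le A_\ell\le C|\ell|^{2s}$ for some $s\ge8$.
\item[(H2)] $0\le\sigma_\ell\le C|\ell|^{-2}$ and $\sum\sigma_\ell^2<\lambda_2\sum|\ell|^{-2}\sigma_\ell^2$, where $\lambda_2=\min\{\kappa^2,4\}$.
\item[(H3)] $\sigma_\ell\ge c|\ell|^{6-s}$.
\end{itemize}
For example, $A=(1-\eta)(-\Delta)+\eta(-\Delta)^8$ is allowed for every $\eta\in(0,1]$. Condition (H2) says that the ratio of enstrophy input to energy input lies below the second eigenvalue of $-\Delta$. It always holds once $\sigma_{(0,1)}$ is large enough, and it holds for $\sigma_\ell=|\ell|^{-2}$ when $\kappa\ge2$.

Write $P_t^\nu$ for the Markov kernels of \eqref{eq:snse}. In the next three theorems, $c,C,N_0,\nu_0>0$ depend only on $\kappa$, $A$ and $\sigma$.

\begin{Thm}[Viscosity-uniform mixing]\label{thm:mix}
Assume {\rm(H1)--(H3)}. For $0<\nu\le\nu_0$, equation \eqref{eq:snse} has a unique invariant measure $\mu_\nu$, and
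\[
\tv{P^\nu_t(\xi_0,\cdot)-\mu_\nu}\le C(1+\nu\|\xi_0\|^2)\,e^{-c\nu t}\qquad\text{for all }t\ge0,\ \xi_0\in H .
\]
The time scale is optimal: $\tv{P_t^\nu(0,\cdot)-\mu_\nu}\ge c$ for $t\le c/\nu$.
\end{Thm}

Let $\Pi_N$ project onto the modes $|\ell|\le N$. The scheme of \cite{GHM}, applied to \eqref{eq:snse}, is $\xi^0=\Pi_N\xi_0$ and
\begin{equation}\label{eq:scheme}
\xi^n=\xi^{n-1}-\delta\big[\nu A\xi^n+\Pi_N(\mathbf u^{n-1}\cdot\nabla\xi^n)\big]+\Pi_N\sigma\big(W(n\delta)-W((n-1)\delta)\big).
\end{equation}

\begin{Thm}[Long time accuracy with polynomial constants]\label{thm:num}
Assume {\rm(H1)--(H3)}. Let $\nu\le\nu_0$, $\delta\le1$, $N\ge1$, and let $\varphi:H\to[-1,1]$ be $1$-Lipschitz. Then
\[
\sup_{n\delta\ge1}\big|\E\varphi(\xi^n)-\E\varphi(\xi(n\delta))\big|\le C\nu^{-6}(1+\nu\|\xi_0\|^2)^4\,(\delta+N^{-2s})^{1/5}.
\]
Every invariant measure $\mu_\nu^{N,\delta}$ of \eqref{eq:scheme} satisfies $|\int\varphi\,d\mu_\nu^{N,\delta}-\int\varphi\,d\mu_\nu|\le C\nu^{-6}(\delta+N^{-2s})^{1/5}$.
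\end{Thm}

Averaging independent runs of \eqref{eq:scheme} therefore computes $\int\varphi\,d\mu_\nu$ to root mean square accuracy $\eta$ at a cost polynomial in $1/\nu$ and $1/\eta$. We have not optimized the exponents.

For an invariant measure $\mu_\nu$, the mean enstrophy flux through wavenumber $N$ is
\[
\Phi_\nu(N)=\int\ip{\mathbf u\cdot\nabla\xi,\Pi_N\xi}\,\mu_\nu(d\xi).
\]
It cannot exceed the input $I=\frac12\sum\sigma_\ell^2$.

\begin{Thm}[Enstrophy cascade]\label{thm:flux}
Assume {\rm(H1), (H2)}, and $\sigma_{(k,n)}\neq0$ for some $(k,n)$ with $k\ne0$. For $\nu\le\nu_0$ and every invariant measure $\mu_\nu$,
\[
\Phi_\nu(N)\ge c\qquad\text{whenever}\quad N_0\le N\le\nu^{-3/(4s+6)}/|\log\nu| .
\]
Moreover, every limit point as $\nu\to0$ of the laws of $\sqrt\nu\,\xi$ under $\mu_\nu$ gives mass at least $c$ to the nonzero shear flows.
\end{Thm}

\subsubsection*{Earlier Work and Sources of the Method}

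Mixing at fixed $\nu$ is understood for very degenerate noise \cite{HM06,HM08}, and recently for localized noise \cite{LXZ}. The closest precedent for Theorem \ref{thm:mix} is due to Bedrossian and Liss \cite{BL}. They obtained the rate $c\nu$ for finite dimensional systems, including Galerkin truncations of Navier--Stokes, with $c$ depending on the truncation. See also \cite{SW} for a recent inviscid limit in a finite dimensional model. In infinite dimensions, viscosity-uniform results are known for the Burgers equation \cite{BK}. There is also the equilibrium case of the rough noise that preserves the Gaussian enstrophy measure \cite{DD}. Apart from that case, we know of no earlier polynomial bound on the mixing time for an untruncated incompressible fluid with a fixed additive noise, with or without hyperviscosity.

The enstrophy cascade was predicted by Kraichnan \cite{Kr}. Flux laws for the stochastic equations were derived in \cite{BCPW}, conditionally on an anomalous dissipation hypothesis. Unconditional results exist for passive scalars \cite{BCG,BBP}. Theorem \ref{thm:flux} appears to be the first proof of a nonvanishing stationary flux for a 2D fluid with a fixed smooth additive noise. It does not claim that the entire input cascades. The inviscid limit measures in its last assertion were introduced by Kuksin \cite{Ku}; see \cite{GSV} for the problem of their support and \cite{La} for the hyperviscous version. The physical picture of jets which appear and disappear at random is that of \cite{BS,BNT}.

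Several tools are borrowed. The use of enstrophy minus energy near the lowest mode is Marchioro's \cite{Ma}. Damping near the Kolmogorov flow is studied in \cite{BW,WZ,WZZ}. Proposition \ref{prop:mor} is a version that tolerates perturbations of the profile. It combines a positive commutator, as in \cite{GNRS}, with an arctangent weight, as in \cite{Zi}. Couplings by finite dimensional feedback are used as in \cite{BKS,GHM}, and a gain that blows up at the final time as in \cite{Wa}. Our treatment of the Reynolds stress is related to the time-shifted Girsanov method \cite{MRS}. The principal new ingredient is Proposition \ref{prop:lam}.

\subsection{Limitations and Outlook}\label{sec:outlook}

The restriction $s\ge8$ is surely not optimal, but the case $A=-\Delta$ needs a further idea. There the enstrophy balance controls only the $H^1$ norm of the vorticity. Lin and Zeng \cite{LZ} constructed non-shear steady Euler flows arbitrarily close to Couette flow in every $H^r$ with $r<3/2$, and structures of this kind obstruct our main step. On the square torus the lowest eigenspace itself contains non-shear flows; see also \cite{CEW}. The inequality between the two sums in (H2) is used only in Proposition \ref{prop:cond}, and it would be interesting to remove it.

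\subsection*{Organization}

Section \ref{sec:pre} fixes the setting and the coupling tools. Section \ref{sec:lin} contains the linear estimate. Theorems \ref{thm:mix}, \ref{thm:num} and \ref{thm:flux} are proved in Sections \ref{sec:mix}, \ref{sec:num} and \ref{sec:flux}.

\section{Preliminaries}\label{sec:pre}

\subsection{Mathematical setting and moment bounds}

We assume (H1) and (H2) throughout, and say when (H3) is used. The constants $c,C$, and those implicit in $\lesssim$, depend only on $\kappa,A,\sigma$ unless indicated otherwise. Put
\[
\|f\|_r^2=\sum|\ell|^{2r}|f_\ell|^2,\qquad G=(-\Delta)^{-1},\qquad\rho=1-G,\qquad B(f,g)=(\mathcal K*f)\cdot\nabla g .
\]
We have $\ip{B(f,g),g}=0$ and $\ip{B(f,f),Gf}=0$. The H\"older and Sobolev inequalities give
\begin{equation}\label{eq:B}
\begin{gathered}
\|B(f,g)\|_{-2}\lesssim\|f\|\|g\|,\qquad \|B(f,g)\|_1\lesssim\|f\|_2\|g\|_2,\\
\|B(f,g)\|_{-1}\lesssim\min\{\|f\|_1\|g\|,\ \|f\|\|g\|_1\}.
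\end{gathered}
\end{equation}

For $\eps\in(0,1]$, the process $\om(t)=\eps\sqrt\nu\,\xi(t/\nu)$ solves, with a new Wiener process,
\begin{equation}\label{eq:om}
d\om+(A\om+RB(\om,\om))\,dt=\eps\sigma\,dW,\qquad R=\eps^{-1}\nu^{-3/2}.
\end{equation}
Exactly as for the usual viscosity \cite[Chapter 2]{KS}, this equation has pathwise unique solutions in $C_tH\cap L^2_{t,\rm loc}H^s$, and it has invariant measures. It\^o's formula for the polynomial functionals below is justified by Fourier truncation. For $\eps=1$, and uniformly in $R$, it gives
\begin{equation}\label{eq:mom}
\E\|\om(t)\|^2\le e^{-2t}\|\om(0)\|^2+I(1-e^{-2t}),\qquad \E\|\om(t)\|^{2m}\le C_m(1+\|\om(0)\|^{2m}).
\end{equation}
Every invariant measure $\mu$ for $\eps=1$ satisfies
\begin{equation}\label{eq:bal}
\int\ip{A\om,\om}\,d\mu=I,\qquad\text{and hence}\qquad\mu(\|\om\|^2\le4I)\ge\tfrac34 .
\end{equation}

Call a function \emph{zonal} if it depends only on $y$, and \emph{nonzonal} if its $x$-average vanishes. Write $f=\bar f+f_{\ne}$ for the corresponding splitting. We decompose
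\[
\om=\ob+q,\qquad q=\om_{\ne},\qquad\ob=\om_1+z,
\]
where $\om_1$ is the projection onto the modes $(0,\pm1)$. The multiplier $\rho$ vanishes on these two modes and lies in $[1-\lambda_2^{-1},1]$ on all others. With $L_\Omega q=-B(\Omega,q)-B(q,\Omega)$, equation \eqref{eq:om} becomes
\begin{align}
d\ob&=(-A\ob+F)\,dt+\eps\sigma\,d\bar W,\qquad F=-R\,\overline{B(q,q)},\label{eq:zon}\\
dq&=\big(-Aq+RL_{\ob}q-RB(q,q)_{\ne}\big)dt+\eps\sigma\,dW_{\ne}.\label{eq:non}
\end{align}
Fourier coefficients of zonal functions are indexed by $j\in\ZZ\setminus\{0\}$, and $A_j=A_{(0,j)}$. Since $\sum j^2\sigma_{(0,j)}^2<\infty$, the process $Z(t)=\eps\int_0^te^{-(t-t')A}\sigma\,d\bar W(t')$ satisfies
\begin{equation}\label{eq:Z}
\E\sup_{t\le T}\|Z(t)\|_1^2\lesssim\eps^2T,\qquad\E\sup_{t\le2}\|Z(t)\|_s^2\lesssim\eps^2 .
\end{equation}
As $F$ is locally bounded in $H^{-2}$, the process $\ob$ is continuous in $H^s$ when $\ob(0)\in H^s$.

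\subsection{Coupling tools}

We use three standard facts.

First, let $\om'$ solve \eqref{eq:om} with an additional adapted drift $h\,dt$ on the right. By Girsanov's theorem (see \cite[Appendix A]{BKS}), the relative entropy of its law with respect to the law of the solution with the same datum and no drift is at most $\frac1{2\eps^2}\E\int\|\sigma^{-1}h\|^2dt$.

Second, if $D_{\rm KL}(Q\|P)\le D$, then for every event $S$
\begin{equation}\label{eq:ent}
Q(S)\log(1/P(S))\le D+1 .
\end{equation}

Third, we use Harris' theorem \cite{HM11,HMS} in the following form. Suppose a kernel $P$ and a function $V\ge0$ satisfy $PV\le V/8+I$, and that $\tv{P(x,\cdot)-P(x',\cdot)}\le1-p$ whenever $V(x),V(x')\le4I$. Then $P$ has a unique invariant measure $\mu$, and $\tv{P^n(x,\cdot)-\mu}\le C(1+V(x))e^{-cn}$ with $c,C$ depending only on $I$ and $p$.

\begin{Lem}\label{lem:feed}
Assume {\rm(H3)}. Let $\om$ solve \eqref{eq:om}, and let $\lambda(t)$ be one of the processes
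\begin{equation}\label{eq:lambda}
C(R\|\om\|)^{s/(s-1)},\qquad CR\|\ob\|_2+C(R\|q\|)^{s/(s-1)},
\end{equation}
with $C$ large. In the second case assume $\ob(0)\in H^s$. Given $t_*\in(0,1]$, let $\om'$ solve \eqref{eq:om} with the same noise and the additional drift $h=-(\gamma-A)_+w$, where $w=\om'-\om$ and $\gamma=2\lambda+4/(t_*-t)$. Then
\[
\|w(t)\|\le(1-t/t_*)^2\|w(0)\|,\qquad\int_0^{t_*}\|\sigma^{-1}h\|^2dt\lesssim\|w(0)\|^2\int_0^{t_*}(\lambda+t_*^{-1})^{3-6/s}dt .
\]
\end{Lem}

\begin{proof}
We have $|\ip{B(w,f),w}|\lesssim\|f\|\|w\|_1^2$ and $|\ip{B(w,\ob),w}|\lesssim\|\ob\|_2\|w\|^2$. By interpolation, either choice of $\lambda$ gives $R|\ip{B(w,\om),w}|\le\frac12\ip{Aw,w}+\lambda\|w\|^2$. Since $A+(\gamma-A)_+\ge(A+\gamma)/2$, we obtain $\frac12\frac d{dt}\|w\|^2\le-2\|w\|^2/(t_*-t)$. This is the first bound. By (H3), $\|\sigma^{-1}h\|^2\lesssim\gamma^{3-6/s}\|w\|^2$. Finally $\gamma\le4(\lambda+t_*^{-1})/(1-t/t_*)$, which gives the second bound.
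\end{proof}

\section{Monotone functionals near the Kolmogorov flow}\label{sec:lin}

For zonal $\Omega$, let $U$ be the mean-free function with $U'=-\Omega$. On functions of $x$-frequency $k$ we have $L_\Omega=-ik(U+U''G)$. Let $m_0$ be a large absolute constant and $g_k(\eta)=\arctan(\eta/(m_0k))$. For nonzonal $f,\tilde f$ define
\begin{align*}
\cM_\Omega(f,\tilde f)&={\rm Re}\sum_{k\ne0}\sum_{n,n'}g_k\Big(\frac{n+n'}2\Big)(U')_{n-n'}\,\overline{(\rho f)_{k,n}}\,(\rho\tilde f)_{k,n'},\\
\cN(f)&=\sum|k||\ell|^{-3}|f_\ell|^2 .
\end{align*}
The form $\cM_\Omega$ is symmetric and depends linearly on $\Omega$. Also $\|f\|_{-3/2}^2\le\cN(f)\le\|f\|^2$.

\begin{Lem}\label{lem:el}
Let $\Omega=\om_1+z$ be zonal and $0\le r\le s$. Then
\begin{gather}
|\cM_\Omega(f,\tilde f)|\lesssim\|\Omega\|_s\|f\|_{-r}\|\tilde f\|_r,\label{eq:M1}\\
|\cM_\Omega(f,f)|\lesssim\min\{\|\Omega\|_1\|f\|^2,\ \|\Omega\|_{-r}\|f\|_r\|f\|_1\},\label{eq:M2}\\
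|B(f,f)_{(0,j)}|\lesssim|j|^{5/2}\cN(f),\qquad|\ip{\rho L_\Omega f,f}|\lesssim\|z\|_s\,\cN(f).\label{eq:stress}
\end{gather}
\end{Lem}

\begin{proof}
Write $\ell=(k,n)$, $\ell'=(k,n')$, $j=n-n'$. The first two lines follow from $|g_k|\le2$ and Young's convolution inequality in $n$. One uses $|\ell|^r\lesssim|\ell'|^r+|j|^r$, $|j|^r\lesssim|\ell|^r+|\ell'|^r$, and the fact that in one dimension the $H^1$ norm controls the $\ell^1$ norm of the Fourier coefficients.

After symmetrization,
\[
|B(f,f)_{(0,j)}|\le\sum_{k,n}|kj|\,\big||\ell|^{-2}-|\ell'|^{-2}\big|\,|f_\ell||f_{\ell'}| .
\]
The difference of inverse squares is at most $|j|(|\ell|+|\ell'|)(|\ell||\ell'|)^{-2}\lesssim|j|^{3/2}(|\ell||\ell'|)^{-3/2}$. This gives the first bound in \eqref{eq:stress}. Collecting the terms quadratic in $f$ in $\ip{\rho(\Omega+f),B(\Omega+f,\Omega+f)}=0$ gives $\ip{\rho L_\Omega f,f}=\ip{\rho z,B(f,f)}$, and the second bound follows.
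\end{proof}

For $a,\zeta\in(0,1)$ let $\cG$ be the set of zonal $\Omega=\om_1+z$ with $a\le\|\om_1\|\le1/a$ and $\|z\|_s\le\zeta$.

\begin{Prop}\label{prop:mor}
For each $a$ there are $\beta,\zeta_0,c>0$ with the following property. If $\zeta\le\zeta_0$ and $\Omega\in\cG$, the forms $\cE^\pm_\Omega(f,\tilde f)=\ip{\rho f,\tilde f}\pm\beta\cM_\Omega(f,\tilde f)$ satisfy
\[
c\|f\|^2\le\cE^\pm_\Omega(f,f)\le2\|f\|^2,\qquad\cE_\Omega^\pm(Af,f)\ge c\|f\|_s^2,\qquad\pm\cE^\pm_\Omega(L_\Omega f,f)\le-c\,\cN(f).
\]
\end{Prop}

\begin{proof}
It suffices to prove that $\cM_\Omega(L_\Omega f,f)\le-c\,\cN(f)$ for small $\zeta$. Indeed, we can then choose $\beta$ by \eqref{eq:M1}, and afterwards $\zeta_0\ll\beta$ by \eqref{eq:stress}.

Fix $k>1$; negative $k$ is symmetric. Write $g=g_k$, $\ip\eta=(k^2+\eta^2)^{1/2}$, $G_n=\ip n^{-2}$, $\rho_n=1-G_n$, and $D_n=g(n+\frac12)-g(n-\frac12)>0$. Let $f$ evolve by $\dot f=L_\Omega f$, put $p_n=(\rho f)_{k,n}$, and let $\cM^k$ be the $k$th term of $\cM_\Omega(f,f)$. Define the quadratic form $\cR_U$ by
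\[
-\frac1k\frac d{dt}\cM^k=\sum_n\rho_nD_n|(U'p)_n|^2+\cR_U(p).
\]
We shall show that $\cR_U(p)\ge c\sum\ip n^{-3}|p_n|^2$, uniformly in $k$.

\emph{Step 1: $U=\cos y$.} In this case $\dot p_n=-\frac{ik}2\rho_n(p_{n+1}+p_{n-1})$ and $\cM^k=\sum g(n+\frac12)\,{\rm Im}(\bar p_np_{n+1})$. Hence
\[
\frac2k\frac d{dt}\cM^k=\sum_n\rho_n\Big[g(n+\tfrac12)|p_{n+1}|^2-g(n-\tfrac12)|p_{n-1}|^2+D_n{\rm Re}(\bar p_{n-1}p_{n+1})\Big].
\]
Insert $2{\rm Re}(\bar p_{n-1}p_{n+1})=|p_{n-1}|^2+|p_{n+1}|^2-4|(U'p)_n|^2$. We find $\cR_U(p)=\frac12\sum V_n|p_n|^2$, where $V_{-n}=V_n$ and
\begin{align*}
V_n&=\tfrac12\rho_{n+1}\big[3g(n+\tfrac12)-g(n+\tfrac32)\big]-\tfrac12\rho_{n-1}\big[3g(n-\tfrac12)-g(n-\tfrac32)\big]\\
&=(\rho_{n+1}-\rho_{n-1})\big[g(n-\tfrac12)+\tfrac12D_{n-1}\big]-\tfrac12\rho_{n+1}\,g'''(\eta_n)
\end{align*}
for some $\eta_n$ with $|\eta_n-n|\le\frac32$. With $m=m_0k$ we have $g'''(\eta)=2m(3\eta^2-m^2)(m^2+\eta^2)^{-3}$.

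If $0\le n\le m/4$, the first term is nonnegative and $-g'''(\eta_n)\gtrsim m^{-3}$. So $V_n\gtrsim\ip n^{-3}$. If $n>m/4$, then as $m_0\to\infty$, uniformly in $k$ and $n$, the first term is at least $(4\arctan\frac14-o(1))n^{-3}$. Here $4\arctan\frac14>0.97$. On the other hand, for $\eta>0$,
\[
\tfrac12g'''(\eta)\le\eta^{-3}\max_{x>0}\frac{3x^5}{(1+x^2)^3}<0.78\,\eta^{-3}.
\]
Thus $V_n\ge n^{-3}/10$ once $m_0$ is large. By translation and homogeneity, the required bound holds whenever $\Omega\in\cG$ and $z=0$.

\emph{Step 2: dependence on $U$.} In general $\dot p=-ik(U+T)p$, where
\[
T_{nn'}=U_j\Big[\frac{\rho_n}{\rho_{n'}}-1-j^2G_{n'}\frac{\rho_n}{\rho_{n'}}\Big],\qquad j=n-n'.
\]
If $M$ is the Hermitian matrix of $\cM^k$, the matrix of $\cR_U$ is
\begin{equation}\label{eq:mat}
-i[U,M]-U'\rho DU'-i(T^*M-MT).
\end{equation}
Its $(n,n')$ entry is a sum over $j+l=n-n'$ of multiples of $U_jU_l$. Put $\eta=(n+n')/2$, $J=|j|+|l|$, and $e=J^3\ip n^{-3/2}\ip{n'}^{-3/2}$. Every point $\eta'$ within $J$ of both $n$ and $n'$ satisfies $\ip{\eta'}^{-3}\lesssim e$. Moreover $|g'|\lesssim\ip\cdot^{-1}$ and $|g'''|+|G'|\lesssim\ip\cdot^{-3}$.

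In the first two terms of \eqref{eq:mat}, the coefficient of $(U')_j(U')_l$ is
\[
\frac{g(\eta+j/2)-g(\eta-j/2)}j-(\rho D)_{n-j}=g'(\eta)-g'\Big(\eta+\frac{l-j}2\Big)+O(J^2e).
\]
After symmetrization in $j$ and $l$ this is $O(J^2e)$.

In the last term of \eqref{eq:mat}, the relevant entries of $T$ and $T^*$ both equal $U_j[-j^2G(\eta)+O(j^2Je)]$. Those of $M$ equal $(U')_l\,g(\eta\pm j/2)$. The leading products cancel, and what remains is $O(j^2Je\,|U_j||(U')_l|)$.

Since $J\le2|j||l|$, the symmetrized coefficient of $U_jU_l$ in \eqref{eq:mat} is $O(|jl|^6\ip n^{-3/2}\ip{n'}^{-3/2})$. Also $\sum|j|^6|U_j|\lesssim\|\Omega\|_6$. Let $U^0$ be the profile of $\om_1$. Young's inequality now gives
\[
|\cR_U(p)-\cR_{U^0}(p)|\le Ca^{-1}\zeta\sum\ip n^{-3}|p_n|^2 .
\]
Together with Step 1, this proves the claim for small $\zeta$.
\end{proof}

\section{Viscosity-uniform contraction}\label{sec:mix}

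We verify the hypotheses of Harris' theorem with constants independent of $R$. Only Section \ref{sec:couple} uses (H3).

\subsection{Reaching a large shear flow}

\begin{Prop}\label{prop:cond}
Let $\eps=1$. There are $a_0\in(0,1)$, $C_0$ and $T_0$ such that for each $T\ge T_0$ there is $p_T>0$ with
\[
\PP\big(a_0e^T\le\|\om_1(T)\|\le e^T/a_0,\ \ \|z(T)+q(T)\|\le C_0\big)\ge p_T
\]
for all $R$ and all data with $\|\om(0)\|^2\le4I$.
\end{Prop}

\begin{proof}
Consider first the equation with the additional drift $h=2\om_1$. The nonlinearity conserves
\[
Y=\sum(\lambda_2|\ell|^{-2}-1)|\om_\ell|^2\le(\lambda_2-1)\|\om_1\|^2 .
\]
All weights except those of $\om_1$ are nonpositive, so dissipation of the other modes increases $Y$. The It\^o correction is $c_0=\sum(\lambda_2|\ell|^{-2}-1)\sigma_\ell^2$, which is positive by (H2). Therefore
\[
\frac d{dt}\E Y\ge2(\lambda_2-1)\E\|\om_1\|^2+c_0\ge2\max\{\E Y,0\}+c_0 .
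\]
Since $Y(0)\ge-4I$, we get $\E\|\om_1(T)\|^2\gtrsim e^{2T}$ for $T\ge T_0$.

Next, $\frac d{dt}\E\|\om\|^2\le2\E\|\om\|^2+C$ and $\frac d{dt}\E\|\om\|^4\le4\E\|\om\|^4+C\E\|\om\|^2$. Hence $\E\|\om(T)\|^4\lesssim e^{4T}$. The drift does not affect $\ip{\rho\om,\om}$, so $\E\|z(T)+q(T)\|^2\lesssim1$.

By the Paley--Zygmund and Markov inequalities, the stated event has probability at least $c$ for the modified equation, with suitable $a_0$ and $C_0$. Since (H2) forces $\sigma_{(0,1)}>0$, the relative entropy is at most $Ce^{2T}$. Now apply \eqref{eq:ent}.
\end{proof}

From now on we take $\eps=e^{-T}$, so that the shear flow just produced has size of order one. Let $a_i=10^{-i}a_0$ and $\cA_i=\{\om_1:a_i\le\|\om_1\|\le1/a_i\}$. We use $\cG$ and $\cE^\pm$ with $a=a_3$.

The parameters are chosen in this order: $\zeta\le\zeta_0$, then $\eps$ small, then $R$ large. Unlabelled constants depend on none of the three. The symbol $o(1)$ refers to $R\to\infty$, uniformly in the data. Set
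\[
K=R^{1/(2s+3)},\qquad\Gamma=K^{2s},\qquad X=\Gamma^{-1}\log^2R .
\]
Since $s\ge8$, we have $K\le R^{1/19}$ and $\Gamma=RK^{-3}\ge R^{16/19}$. Define two sets of laminar states,
\begin{align*}
\cL_1&=\{\om_1\in\cA_1,\ \|z\|_s\le\zeta/16,\ \|q\|\le R^{-7/20}\},\\
\cL_2&=\{\om_1\in\cA_2,\ \|z\|_s\le\zeta/8,\ \|q\|^2\le X\}.
\end{align*}

\subsection{Laminarization}

\begin{Prop}\label{prop:lam}
If $\om_1(0)\in\cA_0$ and $\|z(0)+q(0)\|\le C_0\eps$, then for all $R\ge1$
\[
\int_0^1\PP(\om(t)\notin\cL_1)\,dt\le C_\zeta\,\eps .
\]
\end{Prop}

\begin{proof}
It\^o's formula for $\ip{\rho\om,\om}$ gives
\begin{equation}\label{eq:budget}
\sup_{t\le2}\E\|z+q\|^2+\E\int_0^2\|z+q\|_s^2\,dt\lesssim\eps^2 .
\end{equation}
The energy $E=\|\om\|_{-1}^2$ satisfies $dE=(-2E+O(\|z+q\|_s^2+\eps^2))\,dt+dM$, where $d\ip M\lesssim\eps^2E\,dt$. So $\E|E(t)-e^{-2t}E(0)|\lesssim\eps$ for $t\le1$. Let $b_0=b_0(\zeta)$ be a small constant, fixed below. Apart from a set of $(t,\text{sample})$ of measure $C_\zeta\eps$, we have $\om_1\in\cA_1$, $\|z\|_s\le\zeta/16$ and $\|q\|\le b_0$.

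For $b=2^{-i}b_0\ge R^{-7/20}$, $i\ge0$, let
\[
S_b(t_0)=\{\ob(t_0)\in\cG,\ b/2<\|q(t_0)\|\le b\}.
\]
Summing over $b$, it suffices to show that
\begin{equation}\label{eq:rare}
\int_0^1\PP(S_b(t_0))\,dt_0\lesssim\eps^2b^{1/6}.
\end{equation}

Fix $b$ and $t_0$, and work on $S_b(t_0)$. The window $\mathcal I=[t_0,t_0+b^{-1/2}/R]$ has length at most $b^{7/3}$. Freeze $\Omega=\ob(t_0)$, and put $v=\ob-\Omega$ and $\cE^\pm=\cE^\pm_\Omega$. With $f=B(q,q)_{\ne}-L_vq$, equation \eqref{eq:non} gives
\begin{equation}\label{eq:frozen}
d\cE^\pm(q,q)=\big[2R\cE^\pm(L_\Omega q,q)-2\cE^\pm(Aq+Rf,q)+O(\eps^2)\big]dt+dM^\pm,
\end{equation}
where $M^\pm(t_0)=0$ and $d\ip{M^\pm}\lesssim\eps^2\|q\|^2dt$. Let $\tau$ be the first time in $\mathcal I$ at which $\|q\|=C_*b$, or the right endpoint if there is none. Here $C_*$ is a large constant. Consider the three conditions
\begin{equation}\label{eq:three}
\frac1{|\mathcal I|}\int_{\mathcal I}\|q\|_s^2\,dt\le b^{-1/4},\qquad\sup_{\mathcal I}\|Z_{t_0}\|_1\le b,\qquad\sup_{[t_0,\tau]}|M^\pm|\le b^{25/12},
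\end{equation}
where $Z_{t_0}$ is the convolution $Z$ restarted at $t_0$. By \eqref{eq:budget}, the probability that the first fails has $t_0$-integral $\lesssim\eps^2b^{1/4}$. By \eqref{eq:Z} and Doob's inequality, the other two fail with probability $\lesssim\eps^2b^{1/6}$. So \eqref{eq:rare} follows if the three conditions cannot all hold on $S_b(t_0)$. Suppose that they do.

Interpolation and Jensen's inequality give, for $r=1,2$,
\[
R\int_{t_0}^\tau\|q\|_r^2\,dt\lesssim b^{-1/2}\,b^{2-2r/s}\,b^{-r/(4s)}\le b^{3/2-9r/32}.
\]
In particular $R\int_{t_0}^\tau\|q\|_1dt\lesssim b^{23/64}$. By \eqref{eq:zon} and \eqref{eq:B}, on $[t_0,\tau]$ we have
\[
\|v\|_1\lesssim|\mathcal I|^{7/16}\|\Omega\|_s+R\int_{t_0}^\tau\|q\|_2^2\,dt+b\lesssim b^{15/16}.
\]
Consequently, by \eqref{eq:M1} and \eqref{eq:B},
\[
R\int_{t_0}^\tau|\cE^\pm(f,q)|\,dt\lesssim R\int_{t_0}^\tau\|q\|\big(\|q\|_1+\|v\|_1\big)\|q\|_1\,dt\lesssim b^{71/32}+b^{147/64}.
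\]
The viscous term in \eqref{eq:frozen} contributes at most $C|\mathcal I|b^{-1/4}\le Cb^{25/12}$. The It\^o and martingale terms are no larger. Proposition \ref{prop:mor} now yields, for $t\in[t_0,\tau]$,
\[
\pm\big[\cE^\pm(q,q)\big]_{t_0}^t+cR\int_{t_0}^t\cN(q)\,dt'\le Cb^{25/12}.
\]
Choose $C_*$ large and then $b_0$ small. The inequality for $\cE^+$ shows that $\tau$ is the right endpoint of $\mathcal I$, and that
\begin{equation}\label{eq:upper}
R\int_{\mathcal I}\cN(q)\,dt\lesssim b^2 .
\end{equation}
The inequality for $\cE^-$ shows that $\|q\|\gtrsim b$ throughout $\mathcal I$.

On at least half of $\mathcal I$ we have $\|q\|_s^2\le2b^{-1/4}$. At these times, interpolation gives
\[
\cN(q)\ge\|q\|_{-3/2}^2\ge\|q\|^{2+3/s}\|q\|_s^{-3/s}\gtrsim b^{2+27/64}.
\]
Hence $R\int_{\mathcal I}\cN(q)\,dt\gtrsim b^{2-5/64}$. This contradicts \eqref{eq:upper} when $b_0$ is small.
\end{proof}

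\subsection{Persistence of the laminar state}

Put $\cD(w)=R\cN(w)+\|w\|_s^2$. Treating $|\ell|\le K$ and $|\ell|>K$ separately, we see that for nonzonal $w$
\begin{equation}\label{eq:D}
\|w\|_r^2\le K^{2r-2s}\,\cD(w),\qquad0\le r\le s .
\end{equation}

\begin{Lem}\label{lem:per}
Let $\om$ solve \eqref{eq:om} with an additional adapted zonal drift $h$, and let $\|q(0)\|\le R^{-7/20}$. Let $\tau\le2$ be a stopping time before which $\ob\in\cG$, $\|q\|\le R^{-1/3}$ and $\|h\|_1\le\Gamma/\log R$. The following hold for large $R$.

{\rm(i)} Suppose $w$ is nonzonal and $dw=(-Aw+RL_{\ob}w-Rf)\,dt+\iota\eps\sigma\,dW_{\ne}$, with $\iota\in\{0,1\}$. Then, before $\tau$,
\[
d\cE^+_{\ob}(w,w)\le\big(-c\cD(w)+CR\|f\|_{-1}\|w\|_1+C\iota\eps^2\big)dt+dM,\qquad d\ip M\lesssim(\iota\|w\|^2+\|w\|^4)\,dt .
\]

{\rm(ii)} Let $X_0=\|q(0)\|^2+X$. With probability $1-o(1)$, for all $0\le t'\le t\le\tau$ and all $j$,
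\begin{gather}
\|q(t)\|^2\lesssim e^{-c\Gamma t}\|q(0)\|^2+\Gamma^{-1}\log R,\qquad R\int_{t'}^t\cN(q)\lesssim\eps^2(t-t')+X_0,\label{eq:per}\\
\int_0^te^{-(t-t')A_j}|F_j(t')|\,dt'\lesssim|j|^{5/2}\big(\eps^2|j|^{-2s}+X_0\min\{1,R|j|^{-2s}\}\big).\label{eq:conv}
\end{gather}
\end{Lem}

\begin{proof}
(i) Apply It\^o's formula, Proposition \ref{prop:mor} and \eqref{eq:M1}. There is no cross variation, since $\bar W$ and $W_{\ne}$ are independent. It remains to bound the contribution $\beta\cM_{-A\ob+F+h}(w,w)$ of the drift of $\ob$. By \eqref{eq:M2}, \eqref{eq:B} and \eqref{eq:D}, it is at most a constant times
\[
\|w\|_s\|w\|_1+R\|q\|^2\|w\|_2\|w\|_1+\|h\|_1\|w\|^2\le\Big(K^{1-s}+R^{-2/3}K^6+\frac1{\log R}\Big)\cD(w).
\]
This is $o(1)\cD(w)$.

(ii) Take $w=q$ and $f=B(q,q)_{\ne}$. Then
\begin{equation}\label{eq:absorb}
R\|f\|_{-1}\|q\|_1\lesssim R\|q\|\|q\|_1^2\le R^{-1/3}K^5\,\cD(q)=o(1)\cD(q).
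\end{equation}
So $\mathsf e=\cE^+_{\ob}(q,q)$ satisfies $d\mathsf e\le(-2c\cD(q)+C\eps^2)\,dt+dM$, with $d\ip M\lesssim\min\{1,\Gamma^{-1}\cD(q)\}\,dt$.

For fixed $t'$, the exponential martingale inequality gives
\[
M(t)-M(t')\le c\int_{t'}^t\cD(q)+C\Gamma^{-1}\log R\qquad\text{for all }t\in[t',\tau],
\]
outside an event of probability $R^{-3}$. Apply this on a grid of mesh $R^{-2}$. On each cell, the stopped martingale oscillates by more than $\Gamma^{-1}$ with probability at most $2e^{-cK^6}$. Hence, with probability $1-o(1)$, for all $t'\le t\le\tau$,
\[
\mathsf e(t)+c\int_{t'}^t\cD(q)\le\mathsf e(t')+C\eps^2(t-t')+C\Gamma^{-1}\log R .
\]
Recall that $\cD(q)\gtrsim\Gamma\mathsf e$. On an interval of length $1/\Gamma$ ending at $t$, this inequality first shows that $\mathsf e\ge\mathsf e(t)-C\Gamma^{-1}\log R$. It then gives $(1+c)\,\mathsf e(t)\le\mathsf e(t-1/\Gamma)+C\Gamma^{-1}\log R$. Both parts of \eqref{eq:per} follow.

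By \eqref{eq:stress}, $|F_j|\lesssim|j|^{5/2}R\cN(q)$. Combining \eqref{eq:per} with the pointwise bound $\cN(q)\lesssim X_0$ gives \eqref{eq:conv}.
\end{proof}

We shall use the elementary bound
\begin{equation}\label{eq:sum}
\Big(\sum_j|j|^{2r+5}\min\{1,R|j|^{-2s}\}^2\Big)^{1/2}\lesssim R^{(r+3)/(2s)},\qquad0\le r\le s .
\end{equation}
Since $X_0\lesssim R^{-7/10}$ and $(s+3)/(2s)\le11/16<7/10$, the right side of \eqref{eq:conv} has $H^s$ norm at most $C\eps^2+o(1)$.

\begin{Prop}\label{prop:per}
Let $\om$ solve \eqref{eq:om} with $\om(0)\in\cL_1\cup\cL_2$. With probability at least $1-C\eps-o(1)$, the bounds \eqref{eq:per} and \eqref{eq:conv} hold on $[0,2]$, and on that interval
\begin{equation}\label{eq:track}
\ob(t)\in\cG,\qquad\|\ob(t)-e^{-tA}\ob(0)\|_s\le2\sqrt\eps .
\end{equation}
\end{Prop}

\begin{proof}
Apply Lemma \ref{lem:per} with $h=0$, stopping when $\ob$ leaves $\cG$ or $\|q\|$ reaches $R^{-1/3}$. By \eqref{eq:Z}, $\sup_{t\le2}\|Z\|_s\le\sqrt\eps$ with probability $1-C\eps$. Duhamel's formula and \eqref{eq:conv} then give the inequality in \eqref{eq:track} up to $\tau$. As $e^2<10$, this inequality and \eqref{eq:per} show that neither stopping condition is met before time $2$.
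\end{proof}

Start \eqref{eq:om} from any datum with $\|\om(0)\|^2\le4I\eps^2$. By Proposition \ref{prop:cond} and rescaling, the hypothesis of Proposition \ref{prop:lam} holds at time $T=\log(1/\eps)$ with probability at least $p_T$. Given such a state, there is $t_0\le1$ such that $\om(T+t_0)\in\cL_1$ with probability at least $1/2$. Proposition \ref{prop:per} then gives
\begin{equation}\label{eq:reach}
\PP(\om(T+2)\in\cL_2)\ge p_T/4\qquad\text{for all large }R .
\end{equation}

\subsection{Coupling of laminar states}\label{sec:couple}

\begin{Prop}\label{prop:couple}
Assume {\rm(H3)}. There is $p>0$, independent of large $R$, such that the laws at time $2$ of any two solutions of \eqref{eq:om} starting in $\cL_2$ are at total variation distance at most $1-p$.
\end{Prop}

\begin{proof}
Let $\om$ be the first solution. Drive the second, $\om'=\ob'+q'$, with the same noise and an additional drift $h$, which will be zonal on $[0,1]$.

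\emph{Step 1: the zonal parts.} Choose a deterministic zonal path $\chi$ with $\chi(0)=\ob'(0)-\ob(0)$ and $\chi=0$ for $t\ge1/2$, as follows. Its component on $|j|\ge2$ is $(1-2t)_+e^{-tA}(z'(0)-z(0))$. Its lowest component $\chi_1$ has bounded derivative, and $\|e^{-t}\om_1(0)+\chi_1(t)\|\in[a_2/3,1/a_2]$ for $t\le1$. Such a $\chi_1$ exists because an annulus in the plane is connected. Put
\[
v=\ob'-\ob-\chi,\qquad\gamma(t)=\frac2{1+X-t},\qquad h=\dot\chi+A\chi-(\gamma-A)_+v .
\]
Then $\|\dot\chi+A\chi\|_s\lesssim1$, $v(0)=0$, and
\[
\dot v_j=-\max\{A_j,\gamma\}\,v_j+F_j'-F_j .
\]

Let $\tau\le1$ be the first time at which $\ob$ or $\ob'$ leaves $\cG$, or $\|q\|$ or $\|q'\|$ reaches $R^{-1/3}$. Before $\tau$ we have $\|h\|_1\lesssim1/X$, so Lemma \ref{lem:per} applies to both solutions with $X_0\le2X$. Let $S$ be the event on which its conclusions hold for $\om'$ and those of Proposition \ref{prop:per} hold for $\om$. Then $\PP(S)\ge3/4$.

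On $S$ and up to $\tau$, $|v_j|$ is bounded by a constant times the right side of \eqref{eq:conv}. Thus $\|v\|_s\le C\eps^2+o(1)$. By \eqref{eq:track} and the choice of $\chi$, the function $\ob'=\ob+\chi+v$ stays in the interior of $\cG$. Hence $\tau=1$ on $S$.

Next, $\exp(-\int_{t'}^t\gamma)=(1+\gamma(t)(t-t')/2)^{-2}$. Split $[0,t]$ into intervals of length $1/\gamma(t)\ge X/2$, and apply \eqref{eq:stress} and \eqref{eq:per} on each. This gives
\begin{equation}\label{eq:vj}
|v_j(t)|\lesssim|j|^{5/2}/\gamma(t).
\end{equation}
By (H3) it follows that
\[
\|\sigma^{-1}(\gamma-A)_+v\|^2\lesssim\sum_{A_j\le\gamma}|j|^{2s-7}\lesssim\gamma^{1-3/s}.
\]
Therefore $\int_0^1\|\sigma^{-1}h\|^2dt\lesssim1$ on $S$.

On $[1-X,1]$ we have $\gamma\ge1/X$. As $RX\ge1$, the bounds \eqref{eq:vj} and \eqref{eq:conv} give $|v_j|\lesssim|j|^{5/2}X\min\{1,R|j|^{-2s}\}$ there. By \eqref{eq:sum} and \eqref{eq:per}, on $S$,
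\begin{equation}\label{eq:vsmall}
\|v\|\lesssim XR^{3/(2s)},\qquad\|v\|_1\lesssim XR^{2/s},\qquad\|q\|^2+\|q'\|^2\lesssim X\qquad\text{on }[1-X,1].
\end{equation}

\emph{Step 2: the nonzonal parts.} On $[1-X,1]$, the difference $w=q'-q$ satisfies the equation in Lemma \ref{lem:per}(i) with $\iota=0$ and $f=(B(w,q')+B(q,w))_{\ne}-L_vq'$. By \eqref{eq:B},
\[
\|f\|_{-1}\lesssim(\|q\|+\|q'\|)\|w\|_1+\|v\|_1\|q'\| .
\]
The first term is absorbed as in \eqref{eq:absorb}. For the second we use Young's inequality and \eqref{eq:D}. Before $\tau$, and as long as \eqref{eq:vsmall} holds, we obtain
\[
d\cE^+_{\ob}(w,w)\le\big(-c\Gamma\cE^+_{\ob}(w,w)+C\Gamma K^8X^3R^{4/s}\big)dt+dM .
\]
Multiply by $e^{c\Gamma(t-1)}$, stop when one of these conditions fails, and take expectations. The result is
\[
\E\big[1_S\|w(1)\|^2\big]\lesssim e^{-c\log^2R}+K^8X^3R^{4/s}=o(1)\,X^2R^{3/s}.
\]
In the last step we used $K^8XR^{1/s}=K^{10+3/s-2s}\log^2R\to0$. So $\|\om'(1)-\om(1)\|\lesssim XR^{3/(2s)}$ on an event $S'\subset S$ with $\PP(S')\ge1/2$.

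\emph{Step 3: exact coupling.} From time $1$ use Lemma \ref{lem:feed} with $t_*=1/R$ and the second choice in \eqref{eq:lambda}. Afterwards set $h=0$. On $S'$ we have $\lambda\lesssim R$, so the cost $\int\|\sigma^{-1}h\|^2dt$ of this step is at most
\[
CX^2R^{3/s}R^{2-6/s}=CR^{6/(2s+3)-3/s}\log^4R=o(1).
\]
On $S'$ we have thus achieved $\om'(2)=\om(2)$ at a total cost below a constant $C$.

Now switch $h$ off as soon as its accumulated cost reaches $C$. This changes nothing on $S'$. Let $P$ and $P'$ be the two laws in the statement, and let $Q$ be the law of $\om'(2)$. Then $\tv{P-Q}\le1/2$ and $D_{\rm KL}(Q\|P')\le C\eps^{-2}$. For any Borel set $O$, either $P(O)\ge1/4$ or $Q(O^c)\ge1/4$. In the second case \eqref{eq:ent} bounds $P'(O^c)$ from below. Hence $P(O)+P'(O^c)\ge p$ for all $O$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mix}]
Fix $\zeta$ and $\eps$ as above. Total variation is unaffected by rescaling, so we may return to the kernels $P_t$ of \eqref{eq:om} with $\eps=1$. By \eqref{eq:reach} and Proposition \ref{prop:couple}, for all small $\nu$,
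\[
\tv{P_{T+4}(x,\cdot)-P_{T+4}(x',\cdot)}\le1-p\,p_T^2/16\qquad\text{if }\|x\|^2,\|x'\|^2\le4I .
\]
Harris' theorem with $V=\|\cdot\|^2$, together with \eqref{eq:mom}, gives a unique invariant measure $\mu$ and
\begin{equation}\label{eq:mix}
\tv{P_t(x,\cdot)-\mu}\le C(1+\|x\|^2)e^{-ct}.
\end{equation}
This is the upper bound.

For the lower bound, Proposition \ref{prop:cond} and \eqref{eq:bal} give $\mu(\|\om\|\ge1)\ge c$. On the other hand, $P_t(0,\{\|\om\|\ge1\})\le2It$ by \eqref{eq:mom}.
\end{proof}

\section{Uniform in time weak error of the numerical scheme}\label{sec:num}

In this section $\eps=1$ and $R=\nu^{-3/2}$. The sequence $\om^n=\sqrt\nu\,\xi^n$ solves the same scheme for \eqref{eq:om}, with time step $\bar\delta=\nu\delta$. Each step is a coercive linear problem. Testing it with $\om^n$ gives $(1+\bar\delta)\|\om^n\|\le\|\om^{n-1}+\Pi_N\sigma\Delta W_n\|$, where $\Delta W_n$ is the noise increment. Expanding even powers, we obtain
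\begin{equation}\label{eq:dmom}
\E\|\om^n\|^{2m}\le e^{-cn\bar\delta}\|\om^0\|^{2m}+C_m .
\end{equation}
Put $\theta=\bar\delta+N^{-2s}$.

\begin{Lem}\label{lem:loc}
Let $\om(0)=x$, $\om^0=\Pi_Nx$, and $t=n\bar\delta\in[\theta^{2/7},4\theta^{2/7}]$ with $t\le1$. Then
\[
\big(\E\|\om(t)-\om^n\|^2\big)^{1/2}\lesssim R^2(1+\|x\|)^3\,\theta^{1/2}.
\]
\end{Lem}

\begin{proof}
Let $S_i=\Pi_N(1+\bar\delta A)^{-i}$. Let $Y(r)$ and $Y^i$ be the exact and discrete solutions with $R=0$. Then
\[
\om(t)=Y(t)-R\int_0^te^{-(t-r)A}B(\om,\om)\,dr,\qquad\om^n=Y^n-R\bar\delta\sum_{i=1}^nS_{n-i+1}B(\om^{i-1},\om^i).
\]
All four processes have norm $O(1+\|x\|)$ in $L^m(\PP;H)$ for each $m$. As maps from $H^{-2}$ to $H$, the two kernels have norms $\lesssim(t-r)^{-1/8}$ and $\lesssim((n-i+1)\bar\delta)^{-1/8}$. By \eqref{eq:B}, the differences $\om-Y$ and $\om^i-Y^i$ are $O(R(1+\|x\|)^2t^{7/8})$ in these spaces. Replacing $\om$ by $Y$ inside both nonlinear terms therefore costs
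\[
O\big(R^2(1+\|x\|)^3t^{7/4}\big)=O\big(R^2(1+\|x\|)^3\theta^{1/2}\big).
\]

It remains to compare explicit Gaussian expressions. Since $\sup_{u\ge0}|e^{-iu}-(1+u)^{-i}|\lesssim1/i$, we have
\[
\|e^{-rA}-S_i\|_{H\to H}\lesssim\min\{1,\theta/r\}\qquad\text{if }|r-i\bar\delta|\le\bar\delta .
\]
By the It\^o isometry, $Y(r)-Y^i$ is then $O(\|x\|\min\{1,\theta/r\}+\theta^{1/2})$ in each $L^m(\PP;H)$. If also $r\le i\bar\delta$, both symbols are $\lesssim\min\{1,(rA_\ell)^{-1}\}$. Hence $\|e^{-rA}-S_i\|_{H^{-2}\to H}\lesssim r^{-1/8}(\theta/r)^{1/2}$. After integration in $r$, the remaining difference is $O(R(1+\|x\|)^2\theta^{1/2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:num}]
Let $\phi(x)=\varphi(x/\sqrt\nu)$. It is bounded by $1$ and is $R^{1/3}$-Lipschitz. We claim that
\begin{equation}\label{eq:lip}
|P_t\phi(x)-P_t\phi(x')|\lesssim R^{3/2}e^{-ct}(1+\|x\|+\|x'\|)^{7/2}\|x-x'\|,\qquad t\ge0 .
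\end{equation}
Apply Lemma \ref{lem:feed} with $t_*=1$ and the first choice in \eqref{eq:lambda}. By \eqref{eq:mom}, the relative entropy is at most $CR^3(1+\|x\|)^3\|x-x'\|^2$. For $t\le1$, the claim follows from Pinsker's inequality and $\|w(t)\|\le\|x-x'\|$. For $t\ge1$, put $\psi=P_{t-1}\phi-\int\phi\,d\mu$. By \eqref{eq:mix}, $|\psi|\lesssim e^{-ct}(1+\|\cdot\|^2)$. The Cauchy--Schwarz inequality bounds $|P_1\psi(x)-P_1\psi(x')|$ by the Hellinger distance of the two laws times $C(P_1\psi^2(x)+P_1\psi^2(x'))^{1/2}$. The squared Hellinger distance is at most the relative entropy. This proves \eqref{eq:lip}.

We may assume that $\theta^{1/5}<\nu^6$, since otherwise the theorem is trivial. If $n\delta\ge1$, then $t=n\bar\delta\ge\nu\ge\theta^{2/7}\ge\bar\delta$. So $[0,t]$ can be divided by grid points $t_i=n_i\bar\delta$ into intervals with lengths in $[\theta^{2/7},4\theta^{2/7}]$.

Let $\tilde\om_i$ be the value at $t_{i+1}$ of the exact solution started from $\om^{n_i}$ at time $t_i$. For $i=0$, start it from $x=\sqrt\nu\,\xi_0$ instead. By the Markov property,
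\[
\E\phi(\om^n)-P_t\phi(x)=\sum_i\E\big[P_{t-t_{i+1}}\phi(\om^{n_{i+1}})-P_{t-t_{i+1}}\phi(\tilde\om_i)\big].
\]
By \eqref{eq:lip}, Lemma \ref{lem:loc} and the moment bounds, this is at most
\[
CR^{7/2}(1+\|x\|)^{13/2}\,\theta^{1/2}\sum_ie^{-c(t-t_{i+1})}\lesssim\nu^{-21/4}(1+\|x\|)^{13/2}\,\theta^{3/14}
\]
in absolute value. The first assertion follows. By \eqref{eq:dmom}, invariant measures of the rescaled scheme have uniformly bounded moments. Integrating the first assertion against $\mu_\nu^{N,\delta}$ and letting $n\to\infty$ gives the second.
\end{proof}

\section{Enstrophy flux in the inviscid limit}\label{sec:flux}

\begin{proof}[Proof of Theorem \ref{thm:flux}]
By hypothesis, $c_1=\sum_{k\ne0}(1-|\ell|^{-2})\sigma_\ell^2$ is positive. Let $\om$ solve \eqref{eq:om} with $\om(0)\in\cL_2$. Since $\ip{\rho q,B(q,q)}=0$,
\[
d\ip{\rho q,q}=\big(-2\ip{\rho Aq,q}+2R\ip{\rho L_{\ob}q,q}+c_1\eps^2\big)dt+dM,\qquad d\ip M\lesssim\|q\|^2dt .
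\]
Integrate over $[0,1]$ on the event of Proposition \ref{prop:per}, where $\|q\|^2\le CX$. The boundary terms are $o(1)$. The martingale, stopped when $\|q\|^2$ exceeds $CX$, tends to zero in probability. By \eqref{eq:stress} and \eqref{eq:per}, the second drift term contributes at most $C_1\zeta(\eps^2+o(1))$ in absolute value, with $C_1$ independent of $\zeta$.

Take $\zeta\le c_1/(4C_1)$, and then $\eps$ small. For large $R$, with probability at least $1/2$,
\[
\int_0^1\ip{Aq,q}\,dt\ge\frac{c_1\eps^2}4\qquad\text{and}\qquad\sup_{t\le1}\ip{A\Pi_Nq,q}\lesssim N^{2s}X=(N/K)^{2s}\log^2R .
\]
Since $K\ge\nu^{-3/(4s+6)}$, the last quantity is $o(1)$ for $N\le\nu^{-3/(4s+6)}/|\log\nu|$.

By \eqref{eq:bal} and \eqref{eq:reach}, a stationary solution lies in $\cL_2$ with probability at least $p_T/8$. Undoing the scaling, we conclude that for these $N$
\[
\nu\int\ip{A(1-\Pi_N)\xi,\xi}\,\mu_\nu(d\xi)\ge\frac{p_Tc_1}{128}.
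\]
It\^o's formula for $\|\Pi_N\xi\|^2$ and the balance \eqref{eq:bal} give
\[
\Phi_\nu(N)=\nu\int\ip{A(1-\Pi_N)\xi,\xi}\,\mu_\nu(d\xi)-\frac12\sum_{|\ell|>N}\sigma_\ell^2 .
\]
The flux bound follows once $N_0$ is large.

Finally, the laws of $\sqrt\nu\,\xi$ are tight in $H$ by \eqref{eq:bal}. For each $\eta>0$ and all small $\nu$, they give mass at least $p_T/8$ to the closed set $\{\|q\|\le\eta,\ \|\om_1\|\ge a_2/\eps\}$. The same is true of every limit point. Letting $\eta\to0$ completes the proof.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BW} M. Beck, C. E. Wayne, Metastability and rapid convergence to quasi-stationary bar states for the two-dimensional Navier--Stokes equations, \emph{Proc. Roy. Soc. Edinburgh A} 143 (2013).
\bibitem{BBP} J. Bedrossian, A. Blumenthal, S. Punshon-Smith, The Batchelor spectrum of passive scalar turbulence in stochastic fluid mechanics at fixed Reynolds number, \emph{Comm. Pure Appl. Math.} 75 (2022).
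\bibitem{BCG} J. Bedrossian, M. Coti Zelati, N. Glatt-Holtz, Invariant measures for passive scalars in the small noise inviscid limit, \emph{Comm. Math. Phys.} 348 (2016).
\bibitem{BCPW} J. Bedrossian, M. Coti Zelati, S. Punshon-Smith, F. Weber, Sufficient conditions for dual cascade flux laws in the stochastic 2d Navier--Stokes equations, \emph{Arch. Ration. Mech. Anal.} 237 (2020).
\bibitem{BL} J. Bedrossian, K. Liss, Quantitative spectral gaps for hypoelliptic stochastic differential equations with small noise, \emph{Probab. Math. Phys.} 2 (2021); arXiv:2007.13297.
\bibitem{BE} G. Boffetta, R. Ecke, Two-dimensional turbulence, \emph{Annu. Rev. Fluid Mech.} 44 (2012).
\bibitem{BK} A. Boritchev, S. Kuksin, \emph{One-Dimensional Turbulence and the Stochastic Burgers Equation}, AMS, 2021.
\bibitem{BNT} F. Bouchet, C. Nardini, T. Tangarife, Kinetic theory of jet dynamics in the stochastic barotropic and 2D Navier--Stokes equations, \emph{J. Stat. Phys.} 153 (2013).
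\bibitem{BS} F. Bouchet, E. Simonnet, Random changes of flow topology in two-dimensional and geophysical turbulence, \emph{Phys. Rev. Lett.} 102 (2009).
\bibitem{BKS} O. Butkovsky, A. Kulik, M. Scheutzow, Generalized couplings and ergodic rates for SPDEs and other Markov models, \emph{Ann. Appl. Probab.} 30 (2020).
\bibitem{CEW} M. Coti Zelati, T. Elgindi, K. Widmayer, Stationary structures near the Kolmogorov and Poiseuille flows in the 2d Euler equations, \emph{Arch. Ration. Mech. Anal.} 247 (2023).
\bibitem{DD} G. Da Prato, A. Debussche, Two-dimensional Navier--Stokes equations driven by a space-time white noise, \emph{J. Funct. Anal.} 196 (2002).
\bibitem{GHM} N. Glatt-Holtz, C. Mondaini, Long-term accuracy of numerical approximations of SPDEs with the stochastic Navier--Stokes equations as a paradigm, arXiv:2302.01461.
\bibitem{GSV} N. Glatt-Holtz, V. \v Sver\'ak, V. Vicol, On inviscid limits for the stochastic Navier--Stokes equations and related models, \emph{Arch. Ration. Mech. Anal.} 217 (2015).
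\bibitem{GNRS} E. Grenier, T. Nguyen, F. Rousset, A. Soffer, Linear inviscid damping and enhanced viscous dissipation of shear flows by using the conjugate operator method, \emph{J. Funct. Anal.} 278 (2020).
\bibitem{HM06} M. Hairer, J. Mattingly, Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing, \emph{Ann. of Math.} 164 (2006).
\bibitem{HM08} M. Hairer, J. Mattingly, Spectral gaps in Wasserstein distances and the 2D stochastic Navier--Stokes equations, \emph{Ann. Probab.} 36 (2008).
\bibitem{HM11} M. Hairer, J. Mattingly, Yet another look at Harris' ergodic theorem for Markov chains, \emph{Progr. Probab.} 63 (2011).
\bibitem{HMS} M. Hairer, J. Mattingly, M. Scheutzow, Asymptotic coupling and a general form of Harris' theorem with applications to stochastic delay equations, \emph{Probab. Theory Related Fields} 149 (2011).
\bibitem{Kr} R. Kraichnan, Inertial ranges in two-dimensional turbulence, \emph{Phys. Fluids} 10 (1967).
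\bibitem{Ku} S. Kuksin, The Eulerian limit for 2D statistical hydrodynamics, \emph{J. Stat. Phys.} 115 (2004).
\bibitem{KS} S. Kuksin, A. Shirikyan, \emph{Mathematics of Two-Dimensional Turbulence}, Cambridge University Press, 2012.
\bibitem{La} M. Latocca, Construction of high regularity invariant measures for the 2D Euler equations and remarks on the growth of the solutions, \emph{Comm. Partial Differential Equations} 48 (2023).
\bibitem{LZ} Z. Lin, C. Zeng, Inviscid dynamical structures near Couette flow, \emph{Arch. Ration. Mech. Anal.} 200 (2011).
\bibitem{LXZ} Z. Liu, S. Xiang, Z. Zhang, Exponential mixing for the stochastic Navier--Stokes equation with localized noise, arXiv:2608.28964.
\bibitem{Ma} C. Marchioro, An example of absence of turbulence for any Reynolds number, \emph{Comm. Math. Phys.} 105 (1986).
\bibitem{MRS} J. Mattingly, M. Romito, L. Su, The Gaussian structure of the singular stochastic Burgers equation, \emph{Forum Math. Sigma} 10 (2022).
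\bibitem{SW} A.-S. Sznitman, K. Widmayer, An inviscid limit to an effective energy-enstrophy diffusion process, arXiv:2602.15805.
\bibitem{Wa} F.-Y. Wang, Harnack inequality for SDE with multiplicative noise and extension to Neumann semigroup on nonconvex manifolds, \emph{Ann. Probab.} 39 (2011).
\bibitem{WZ} D. Wei, Z. Zhang, Enhanced dissipation for the Kolmogorov flow via the hypocoercivity method, \emph{Sci. China Math.} 62 (2019).
\bibitem{WZZ} D. Wei, Z. Zhang, W. Zhao, Linear inviscid damping and enhanced dissipation for the Kolmogorov flow, \emph{Adv. Math.} 362 (2020).
\bibitem{Zi} C. Zillinger, Linear inviscid damping for monotone shear flows, \emph{Trans. Amer. Math. Soc.} 369 (2017).
\end{thebibliography}

\end{document}
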